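\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\SV}{\mathsf{SV}}
\newcommand{\algrank}{\operatorname{\mathsf{algrank}}}
\newcommand{\Frac}{\operatorname{Frac}}

\title{Lifting Faithful Homomorphisms to Unbounded Products\\ over Arbitrary Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

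\begin{document}
\maketitle

\begin{abstract}
We prove a local-to-global theorem for algebraic independence that holds over every field. Take $k$ algebraically independent polynomials in $k$ variables, each a product of arbitrarily many factors, and specialise the coefficients. If this creates no new relation among the coefficients of any $k+1$ factors, then the products remain independent. The proof uses a valuation in place of the Jacobian, and the inseparable degree plays no role.

For \emph{any} coefficient-closed class of polynomials of bounded individual degree, this reduces blackbox identity testing for constant sums of \emph{unbounded} products to the same task for constant sums of \emph{constant} products. We also construct explicit faithful homomorphisms, and hitting sets of polynomial size, for products of constant algebraic rank in three settings. The factors may be sparse polynomials of bounded individual degree, read-once formulas of any depth with univariate leaves, or bounded-depth bounded-occur formulas over either class. In particular, we get polynomial time blackbox tests for $\Sigma^{[k]}\Pi\Sigma\Pi$ circuits whose factors have bounded individual degree, for $\Sigma^{[k]}\Pi\Sigma\wedge$ circuits, and for sums of $k$ products of read-once formulas, for every constant $k$. To our knowledge these are new even in characteristic zero.
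\end{abstract}

\section{Introduction}

Polynomials $f_1,\ldots,f_m\in\F[x_1,\ldots,x_n]$ are \emph{algebraically dependent} if $A(f_1,\ldots,f_m)=0$ for some nonzero polynomial $A$ over $\F$. The size of a largest independent subset is their \emph{algebraic rank}, written $\algrank(f_1,\ldots,f_m)$. Polynomials of algebraic rank $k$ behave in many ways as if they had only $k$ variables. This paper is about making that explicit: we want one substitution into few variables, chosen without seeing the polynomials, that preserves their algebraic rank.

\subsubsection*{Faithful homomorphisms and sums of products}

A \emph{generator} is a tuple $G=(G_1,\ldots,G_n)$ of polynomials in some \emph{seed} variables $\w$. We identify it with the homomorphism $f\mapsto f\circ G$.

\begin{definition}[Faithful homomorphisms \cite{BMS13}]
A generator $G$ is \emph{faithful} for $\{f_1,\ldots,f_m\}$ if
$\algrank(f_1\circ G,\ldots,f_m\circ G)=\algrank(f_1,\ldots,f_m)$.
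\end{definition}

Equivalently, $G$ is injective on the algebra $\F[f_1,\ldots,f_m]$ \cite{BMS13,ASSS16}. So a faithful generator with constantly many seeds and polynomial degree gives a polynomial time blackbox polynomial identity test (PIT) for all expressions $A(f_1,\ldots,f_m)$ of polynomial degree.

The main example is a circuit of bounded top fan-in,
\[
  T_1+\cdots+T_k, \qquad T_i=\prod_j g_{ij},
\]
where the factors $g_{ij}$ come from a simple class $\C$ and their number is unbounded. The products $T_i$ have algebraic rank at most $k$, so it suffices to be faithful for them. Agrawal, Saha, Saptharishi and Saxena \cite{ASSS16} achieved this when the factors are linear, and when every variable occurs in only a few factors.

\subsubsection*{Two limitations of the Jacobian}

These constructions keep a minor of the Jacobian nonzero. The first difficulty with this is the characteristic. In characteristic $p$, independent polynomials can have a singular Jacobian. Pandey, Saxena and Sinhababu \cite{PSS18} gave a replacement whose cost grows with a parameter called the \emph{inseparable degree}. Chatterjee and Saptharishi \cite{CS18} used it to construct faithful homomorphisms for sparse polynomials, and for variable-disjoint products of multilinear sparse polynomials, provided the inseparable degree is constant. They asked how essential this parameter is, and pointed out that it obstructs an extension to formulas of larger depth.

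The second difficulty is present in characteristic zero too. The derivative of a long product is a long sum, so the Jacobian of $T_1,\ldots,T_k$ no longer has bounded top fan-in. Dutta, Dwivedi and Saxena \cite{DDS21} handle this for some non-linear factors by expanding logarithmic derivatives into sums of powers, which leads to hitting sets of super-polynomial size.

\subsubsection*{Our results}

We avoid both difficulties by not differentiating. Throughout, $\F$ has arbitrary characteristic. For a class $\C$, let $\Pi\C$ be the set of all \emph{divisors} of products of nonzero members of $\C$. There is no bound on the number of factors or on their multiplicities. Let $\SV_c$ be the Shpilka--Volkovich generator, which has $2c$ seeds and degree $n$ (Section~\ref{sec:gen}).

Our first theorem is a general reduction. Say that $\C$ is \emph{coefficient-closed} if the coefficient of any $x_i^e$ in a member of $\C$ is again a member.

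\begin{theorem}[Lifting]\label{thm:lift}
For all $k,\delta\geq 1$ there is a constant $c$, independent of the field, with the following property. Let $\C$ be a coefficient-closed class of polynomials of individual degree at most $\delta$. Let $G$ be a hitting set generator for the polynomials
\[
  Q(g_1,\ldots,g_c),\qquad g_1,\ldots,g_c\in\C,\quad \deg Q\leq c.
\]
Then $G+\SV_c$ is faithful for every finite subset of $\Pi\C$ of algebraic rank at most $k$.
\end{theorem}

The method also covers some classes of unbounded individual degree. A \emph{read-once formula} is a binary tree of $+$ and $\times$ gates whose leaves are univariate polynomials of any degree (possibly constants), with each variable in at most one leaf. For a class $\C$, let $\C_{\Delta,r}$ be the class computed by \emph{depth-$\Delta$ occur-$r$ formulas over $\C$}. These are trees of depth at most $\Delta$ in which
\begin{itemize}
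\item the leaves are members of $\C$, and each variable appears in at most $r$ leaves;
\item each gate is a sum or a product of any fan-in, or an arbitrary polynomial (for instance, a power) in at most $r$ children.
\end{itemize}
Thus $\C_{0,r}=\C$.

\begin{theorem}[Explicit faithful homomorphisms]\label{thm:main}
Fix constants $k,\delta,r\geq1$ and $\Delta\geq0$. Let $\C$ be either
\begin{enumerate}
\item[(a)] the $s$-sparse polynomials of individual degree at most $\delta$, or
\item[(b)] the read-once formulas, of any depth (here put $s=1$).
\end{enumerate}
There is an explicit generator with $O(1)$ seeds and degree $(ns)^{O(1)}$ that is faithful for every finite subset of $\Pi\C_{\Delta,r}$ of algebraic rank at most $k$. In case (b), the generator is $\SV_c$ for a constant $c$.
\end{theorem}

\begin{corollary}\label{cor:pit}
In the setting of Theorem~\ref{thm:main}, there is an explicit hitting set of size $(nsd)^{O(1)}$ for all polynomials of degree at most $d$ of the form $A(f_1,\ldots,f_m)$, where $f_1,\ldots,f_m\in\Pi\C_{\Delta,r}$ have algebraic rank at most $k$. In particular, there are hitting sets of polynomial size for sums of $k$ products of
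\begin{enumerate}
\item[(i)] sparse polynomials of bounded individual degree;
\item[(ii)] sums of univariates, that is, for $\Sigma^{[k]}\Pi\Sigma\wedge$ circuits;
\item[(iii)] read-once formulas.
\end{enumerate}
Also, the algebraic independence of $k$ members of $\Pi\C_{\Delta,r}$ of degree at most $d$, given as blackboxes, can be decided deterministically with $(nsd)^{O(1)}$ field operations.
\end{corollary}

For polynomials of low total degree, without products, a separate short argument gives a bound that is useful for non-constant $k$ too.

\begin{theorem}\label{thm:lowdeg}
If $f_1,\ldots,f_m$ have total degree at most $\delta$ and algebraic rank at most $k$, then every nonzero $A(f_1,\ldots,f_m)$ has a monomial involving at most $k\delta$ variables. Hence $\SV_{k\delta}$ is faithful for $\{f_1,\ldots,f_m\}$.
\end{theorem}

The bound $k\delta$ is attained by a product of $k$ disjoint multilinear monomials. It gives hitting sets with exponent $O(k\delta)$. In small characteristic, the exponent in \cite{BMS13} is exponential in $k$.

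\subsubsection*{Comparison with earlier faithful homomorphisms}

The products studied in \cite{CS18} fall under Theorem~\ref{thm:main}(a) with $\delta=1$ and $\Delta=0$. We need no bound on the inseparable degree, and the factors need not be variable-disjoint. Taking $\Delta>0$ gives the extension to bounded-depth bounded-read formulas that was left open there. Such formulas may now appear as the factors of unbounded products, so a variable can occur any number of times in the circuit as a whole.

We do \emph{not} remove the inseparable degree from the other setting of \cite{CS18}, namely sparse polynomials of unbounded individual degree. Likewise, our formulas do not allow such polynomials as leaves, whereas those of \cite{ASSS16} do in zero or large characteristic.

\subsubsection*{Comparison with earlier identity tests}

For model (i), polynomial time tests were known for $k=2$ by Bisht and Volkovich \cite{BV25} (see also Chuyoon and Shpilka \cite{ChS26}), and for every constant $k$ when the products are multilinear by Saraf and Volkovich \cite{SarV18}. Note that (i) puts no bound on the bottom fan-in. Even with bounded bottom fan-in $\delta$, the published polynomial time tests that we know of need $k\leq3$ or $\delta\leq2$; see \cite{GW25,KST26} for the history.

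For model (ii), the hitting sets of \cite{DDS21} for circuits of size $S$ have size $S^{O(k\log\log S)}$ and need zero or large characteristic.

For model (iii), Minahan and Volkovich \cite{MV18}, building on Shpilka and Volkovich \cite{SV15}, gave polynomial time tests for sums of constantly many read-once formulas. Bisht, Gupta and Volkovich \cite{BGV23} treated sums of two products and sums of three powers. The lifting theorem for PIT of Kaplan, Shpilka and Tal \cite{KST26} concerns sums of many high powers, and is incomparable with ours.

\subsection{Proof overview}

Let $f_1,\ldots,f_k$ be algebraically independent products.

\begin{description}
\item[Step 1:] Choose $k$ variables $\y$ such that the $f_i$ are independent over the field generated by the other variables. The generator $\SV_k$ can keep any $k$ variables alive. It remains to specialise the coefficients of some $k$-variate polynomials.

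\item[Step 2:] Choose a valuation under which $f_1,\ldots,f_k$ have linearly independent values. The value of a product is the sum of the values of its factors, so some $k$ \emph{factors} already have independent values. We show that the whole valuation is then defined over the algebraic closure of the coefficients of those $k$ factors. Hence the value of any further factor depends on only $k+1$ factors. If the specialisation is faithful on the coefficients of every $k+1$ factors, then all values survive, and so does independence.

\item[Step 3:] In our classes, the coefficients of $k+1$ factors are generated by constantly many members of the class. So we only need a generator that is faithful for tuples of constant size, with no long products. We construct one for each class.
\end{description}

Detecting dimension by valuations goes back to Abhyankar, and to Bieri and Groves \cite{BG84}. The closest uses in PIT that we know of are the multiplicities of factors in \cite{BV25} and the orders of vanishing on a normalised hypersurface in Guo and Wang \cite{GW25}.

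\subsubsection*{Structure of the paper}

Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:val} proves the local-to-global theorem, and Section~\ref{sec:recipe} turns it into a recipe and proves Theorem~\ref{thm:lift}. Section~\ref{sec:apps} proves the remaining results.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

\begin{itemize}
\item For $Y\subseteq[n]$, we write $\x_Y=\{x_i:i\in Y\}$ and $\bar Y=[n]\setminus Y$. A polynomial is \emph{$Y$-free} if it lies in $\F[\x_{\bar Y}]$. The \emph{$Y$-coefficients} of $g$ are its coefficients as an element of $\F[\x_{\bar Y}][\x_Y]$.
\item For a point $\va$ over an extension of $\F$, we write $P(\x_Y,\va_{\bar Y})$ for the result of setting $x_i=a_i$ in $P$ for all $i\notin Y$.
\item Our constructions use polynomially many distinct field elements. If $\F$ is too small, we pass to an extension of logarithmic degree, as is usual in blackbox PIT. \emph{Explicit} means computable with polynomially many field operations.
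\end{itemize}

\subsection{Algebraic independence}

\begin{fact}\label{fact:basic}
The following hold over any field.
\begin{enumerate}
\item[(1)] Polynomials over a field $\E$ are algebraically independent over $\E$ if and only if they are independent when regarded as polynomials over an extension of $\E$.
\item[(2)] If $f_1,\ldots,f_k\in\F[\x]$ are algebraically independent, then they are independent over $\F(\x_{\bar Y})$ for some $Y$ of size $k$.
\item[(3)] If $N$ polynomials of degree at most $D$, where $D\geq1$, are algebraically dependent, then they have a nonzero annihilator of degree at most $D^N$.
\end{enumerate}
\end{fact}

Item (1) holds because an annihilator is a solution of a linear system. For (2), extend $f_1,\ldots,f_k$ to a transcendence basis of $\F(\x)$ using $n-k$ of the variables. Item (3) is a weak form of Perron's bound; see \cite{Plo05,BMS13}.

\subsection{Generators}\label{sec:gen}

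A generator $G$ is a \emph{hitting set generator} for a class if $P\circ G\neq0$ for every nonzero $P$ in the class. It is \emph{$N$-wise faithful} for a class if it is faithful for every set of at most $N$ members. When we add generators, their seeds are disjoint.

Fix distinct $\alpha_1,\ldots,\alpha_n\in\F$. Up to a scaling of coordinates, the generator of \cite{SV15} is
\[
  (\SV_c)_i=\sum_{j=1}^c u_j\prod_{l\neq i}(z_j-\alpha_l).
\]
Thus $\SV_c+\SV_{c'}=\SV_{c+c'}$. Adding $\SV_c$ to a generator preserves faithfulness, since we can set every $u_j$ to zero.

For a generator $G$ and a set $Y$, let $\sigma_{G,Y}:\F[\x_{\bar Y}]\to\F[\w]$ be the substitution $x_i\mapsto G_i$. We apply it to $\F[\x]$ through the $Y$-coefficients, leaving $\x_Y$ alone.

\begin{lemma}\label{lem:revive}
Let $|Y|\leq c$ and $\sigma=\sigma_{G,Y}$. If $\sigma(P)\neq0$, then $P\circ(G+\SV_c)\neq0$. In particular, if $\sigma(f_1),\ldots,\sigma(f_k)$ are algebraically independent over $\F(\w)$, then $G+\SV_c$ is faithful for $\{f_1,\ldots,f_k\}$.
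\end{lemma}

\begin{proof}
Assign a different index $j$ to each $i\in Y$. Substitute $z_j=\alpha_i$ and $u_j=(x_i-G_i)/\prod_{l\neq i}(\alpha_i-\alpha_l)$, and set the unused $u_j$ to zero. This turns $P\circ(G+\SV_c)$ into $\sigma(P)$. For the second statement, take $P=A(f_1,\ldots,f_k)$ with $A\neq0$.
\end{proof}

\subsection{Valuations}

A \emph{valuation} on a field is a map $v$ to $\Gamma\cup\{\infty\}$, where $\Gamma$ is an ordered abelian group, such that $v(a)=\infty$ exactly when $a=0$, and
\[
  v(ab)=v(a)+v(b),\qquad v(a+b)\geq\min(v(a),v(b)).
\]
Equality holds on the right when $v(a)\neq v(b)$. The valuation is \emph{trivial} on a subfield $\K$ if it is zero on $\K\setminus\{0\}$. In that case nonzero elements with distinct values are linearly independent over $\K$. Applying this to monomials, elements with $\mathbb{Z}$-linearly independent values are algebraically independent over $\K$.

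We use two classical extension theorems.

\begin{fact}\label{fact:ext}
\leavevmode
\begin{enumerate}
\item[(1)] A valuation on a field extends to every larger field, possibly with a larger value group \cite[Section 3.1]{EP05}.
\item[(2)] Let $R$ be a subring of a field $\K$, and let $\sigma$ be a homomorphism from $R$ to an algebraically closed field $\E$. Then $\sigma$ extends to a homomorphism $\mathcal O\to\E$, where $R\subseteq\mathcal O\subseteq\K$, the ring $\mathcal O$ is integrally closed in $\K$, and every element of $\mathcal O$ outside the kernel is invertible in $\mathcal O$ \cite[5.18--5.21]{AM69}.
\end{enumerate}
\end{fact}

\section{A Local-to-Global Theorem for Products}\label{sec:val}

In this section $\y=(y_1,\ldots,y_k)$, and ring homomorphisms act on polynomials in $\y$ through their coefficients.

\begin{theorem}\label{thm:local}
Let $R$ be a domain, $\E$ a field, and $\sigma:R\to\E$ a ring homomorphism. Let $\mathcal G\subseteq R[\y]$ be a set of nonzero polynomials. Suppose that $\sigma$ is injective on the subring generated by the coefficients of any $k+1$ or fewer members of $\mathcal G$.

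Let $f_1,\ldots,f_k\in R[\y]$ each divide, in $R[\y]$, a product of members of $\mathcal G$. If $f_1,\ldots,f_k$ are algebraically independent over $\Frac R$, then $\sigma(f_1),\ldots,\sigma(f_k)$ are algebraically independent over $\E$.
\end{theorem}

\begin{proof}
Let $\K$ be the algebraic closure of $\Frac R$. By Fact~\ref{fact:basic}(1), the $f_i$ are independent over $\K$, and we may assume that $\E$ is algebraically closed. Extend $\sigma$ to a ring $\mathcal O\subseteq\K$ as in Fact~\ref{fact:ext}(2).

\paragraph{Fields on which $\sigma$ is injective.}
For $B\subseteq\mathcal G$ with $|B|\leq k+1$, let $R_B$ be the subring generated by the coefficients of the members of $B$. Let $\K_B$ be the algebraic closure of $\Frac R_B$ inside $\K$. Since $\sigma$ is injective on $R_B$, the nonzero elements of $R_B$ are invertible in $\mathcal O$, so $\Frac R_B\subseteq\mathcal O$. Since $\mathcal O$ is integrally closed, $\K_B\subseteq\mathcal O$. A homomorphism from a field is injective, so
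\begin{equation}\label{eq:inj}
  \sigma\text{ is defined and injective on }\K_B\text{ whenever }|B|\leq k+1.
\end{equation}

\paragraph{Factoring.}
Fix a monomial order and write
\[
  f_i=c_i\prod_j h_j^{e_{ij}},
\]
where the $h_j\in\K[\y]$ are irreducible with leading coefficient $1$, and $c_i\in R$ is the leading coefficient of $f_i$. Each $h_j$ divides some $g_j\in\mathcal G$. A polynomial that is irreducible over an algebraically closed field stays irreducible over every extension. Applying this to the factors of $g_j$ over $\K_{\{g_j\}}$ shows that $h_j\in\K_{\{g_j\}}[\y]$. Therefore
\begin{equation}\label{eq:fact}
  \sigma(f_i)=\sigma(c_i)\prod_j\sigma(h_j)^{e_{ij}}.
\end{equation}
We have $\sigma(g)\neq0$ for all $g\in\mathcal G$, and $\sigma(f_i)$ divides a product of such polynomials. Hence $\sigma(f_i)\neq0$, and so $\sigma(c_i)\neq0$.

\paragraph{Choosing a valuation.}
As the $f_i$ are independent, we can define a valuation on $\K(f_1,\ldots,f_k)$ by sending a polynomial in the $f_i$ to its lexicographically least exponent vector. Extend it to a valuation $v$ on $\K(\y)$. Then $v$ is trivial on $\K$, and $v(f_1),\ldots,v(f_k)$ are $\mathbb Z$-linearly independent.

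Since $v(f_i)=\sum_j e_{ij}v(h_j)$, some $k$ of the values $v(h_j)$ are linearly independent. Renumber so that these are $v(h_1),\ldots,v(h_k)$, and put
\[
  B_0=\{g_1,\ldots,g_k\},\qquad \K_0=\K_{B_0}.
\]
The polynomials $h_1,\ldots,h_k\in\K_0[\y]$ are algebraically independent. There are only $k$ variables, so $\K_0(\y)$ is algebraic over $\K_0(h_1,\ldots,h_k)$.

\begin{claim}\label{clm:cancel}
If $a,b\in\K_0[\y]$ are nonzero and $v(a)=v(b)$, then $v(a-\gamma b)>v(a)$ for some $\gamma\in\K_0$.
\end{claim}

\begin{proof}
Let $q=a/b$, so that $v(q)=0$ and $v(q-\gamma)\geq0$ for all $\gamma\in\K_0$. Suppose that $v(q-\gamma)=0$ for all $\gamma\in\K_0$. Every nonzero univariate polynomial $p$ over $\K_0$ splits into linear factors, so $v(p(q))=0$.

Now $q$ is algebraic over $\K_0(h_1,\ldots,h_k)$. Hence there is a relation
\[
  \sum_{\ve}h_1^{e_1}\cdots h_k^{e_k}\cdot p_{\ve}(q)=0
\]
with univariate polynomials $p_\ve$ over $\K_0$, not all zero. The terms with $p_\ve\neq0$ have the pairwise distinct values $\sum_i e_iv(h_i)$, so they cannot sum to zero. Thus $v(q-\gamma)>0$ for some $\gamma\in\K_0$, as required.
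\end{proof}

\paragraph{A basis with distinct values.}
List the monomials in $\y$ as $m_1,m_2,\ldots$. We construct $b_1,b_2,\ldots\in\K_0[\y]$ with pairwise distinct values, such that $b_i-m_i$ lies in the $\K_0$-span of $m_1,\ldots,m_{i-1}$.

To find $b_i$, start with $m_i$. While the current polynomial has the same value as some $b_j$ with $j<i$, use Claim~\ref{clm:cancel} to raise its value by subtracting a multiple of $b_j$. The value strictly increases, so each $j$ is used at most once. The coefficient of $m_i$ stays $1$, so the polynomial never becomes zero. The process therefore ends with a suitable $b_i$.

By triangularity, the $b_i$ form a basis of $\K'[\y]$ for every field $\K_0\subseteq\K'\subseteq\K$, and the $\sigma(b_i)$ form a basis of $\E[\y]$. As the values are distinct and $v$ is trivial on $\K$,
\begin{equation}\label{eq:min}
  v\Big(\sum_i\gamma_ib_i\Big)=\min\{v(b_i):\gamma_i\neq0\}\qquad(\gamma_i\in\K).
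\end{equation}

\paragraph{Specialising the valuation.}
Define $v'$ on $\E[\y]$ by $v'(0)=\infty$ and
\[
  v'\Big(\sum_i\gamma_i\,\sigma(b_i)\Big)=\min\{v(b_i):\gamma_i\neq0\}\qquad(\gamma_i\in\E).
\]
Then $v'$ is unchanged by nonzero scalars. Also $v'(a+b)\geq\min(v'(a),v'(b))$, with equality when the two values differ.

Let $B\supseteq B_0$ have at most $k+1$ elements, and let $h\in\K_B[\y]$. The coordinates of $h$ in the basis $(b_i)$ lie in $\K_B$. By \eqref{eq:inj}, $\sigma$ sends the nonzero coordinates to nonzero elements. So \eqref{eq:min} gives
\begin{equation}\label{eq:same}
  v'(\sigma(h))=v(h).
\end{equation}

We use \eqref{eq:same} twice. First take $h=b_ib_j$, which gives $v'(\sigma(b_i)\sigma(b_j))=v(b_i)+v(b_j)$. Now expand nonzero $a,b\in\E[\y]$ in the basis and multiply out. The product of the two terms of least value has strictly smaller value than every other product of terms. Hence $v'(ab)=v'(a)+v'(b)$, and $v'$ extends to a valuation on $\E(\y)$ that is trivial on $\E$.

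Next take $h=h_j$ and $B=B_0\cup\{g_j\}$. This gives $v'(\sigma(h_j))=v(h_j)$ for \emph{every} $j$. By \eqref{eq:fact},
\[
  v'(\sigma(f_i))=\sum_je_{ij}\,v(h_j)=v(f_i).
\]
These $k$ values are linearly independent, so $\sigma(f_1),\ldots,\sigma(f_k)$ are algebraically independent over $\E$.
\end{proof}

\section{Construction of Faithful Maps for Products}\label{sec:recipe}

\subsection{Recipe for products}

To apply Theorem~\ref{thm:local}, we need the $Y$-coefficients of a factor to be generated by few polynomials. The following notion is a variant of Kalorkoti's measure \cite{Kal85}, in which the generating polynomials are required to lie in the class.

\begin{definition}
A class $\C$ has \emph{local rank $\lambda$}, where $\lambda$ is a function on the positive integers, if the following holds for all $g\in\C$ and $|Y|\leq k$. The $Y$-coefficients of $g$ lie in an $\F$-algebra generated by at most $\lambda(k)$ members of $\C$ that are $Y$-free.
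\end{definition}

We always take $\lambda$ to be positive and non-decreasing.

\begin{lemma}[Recipe]\label{lem:recipe}
Suppose $\C$ has local rank $\lambda$, and $G$ is $(k+1)\lambda(k)$-wise faithful for $\C$. Then $G+\SV_k$ is faithful for every finite subset of $\Pi\C$ of algebraic rank at most $k$.
\end{lemma}

\begin{proof}
It suffices to keep a transcendence basis $f_1,\ldots,f_\ell$ of the set independent, where $1\leq\ell\leq k$. Choose $Y$ of size $\ell$ by Fact~\ref{fact:basic}(2). Put $R=\F[\x_{\bar Y}]$, $\E=\F(\w)$ and $\sigma=\sigma_{G,Y}$, and let $\mathcal G$ be the set of nonzero members of $\C$.

The $Y$-coefficients of any $\ell+1$ members of $\mathcal G$ lie in an algebra generated by at most $(k+1)\lambda(k)$ members of $\C$ that are $Y$-free. On this algebra $\sigma$ agrees with $G$, so it is injective. By Theorem~\ref{thm:local}, $\sigma(f_1),\ldots,\sigma(f_\ell)$ are independent over $\F(\w)$. Now apply Lemma~\ref{lem:revive}.
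\end{proof}

\subsection{Classes of bounded individual degree}

For tuples of constant size we can afford to use Perron's bound directly, in the spirit of the low degree construction in \cite{BMS13}.

\begin{lemma}\label{lem:tuples}
For all $N,\delta\geq1$ there is a constant $c$ such that, if $\C$ and $G$ are as in Theorem~\ref{thm:lift}, then $G+\SV_N$ is $N$-wise faithful for $\C$.
\end{lemma}

\begin{proof}
Let $g_1,\ldots,g_\ell\in\C$ be algebraically independent, with $\ell\leq N$. Choose $Y$ of size $\ell$ by Fact~\ref{fact:basic}(2), and let $\sigma=\sigma_{G,Y}$. Each $g_i$ has degree at most $N\delta$ in $\x_Y$. Together they have at most $N(\delta+1)^N$ $Y$-coefficients, all in $\C$. Put $D=(N\delta)^N$ and $M=\binom{D+N}{N}$.

Form the matrix whose rows list the $Y$-coefficients of the products $g_1^{e_1}\cdots g_\ell^{e_\ell}$ with $\sum_i e_i\leq D$. There are at most $M$ rows, and they are linearly independent over $\F(\x_{\bar Y})$. So the matrix has a nonzero minor using all its rows. This minor is a polynomial of degree at most $MD$ in the $Y$-coefficients of the $g_i$.

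Take $c=\max(MD,\,N(\delta+1)^N)$. Then $G$ keeps the minor nonzero, so $\sigma(g_1),\ldots,\sigma(g_\ell)$ have no annihilator of degree at most $D$ over $\F(\w)$. By Fact~\ref{fact:basic}(3) they are independent over $\F(\w)$, and Lemma~\ref{lem:revive} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
The class $\C$ has local rank $\lambda(k)=(\delta+1)^k$, since it contains the $Y$-coefficients of its members. Let $N=(k+1)\lambda(k)$. Let $c$ be the larger of $N+k$ and the constant in Lemma~\ref{lem:tuples}. Then $G+\SV_N$ is $N$-wise faithful for $\C$. By Lemma~\ref{lem:recipe}, $G+\SV_{N+k}$ has the required property, and hence so does $G+\SV_c$.
\end{proof}

\section{Explicit Faithful Maps and Applications to PIT}\label{sec:apps}

By Lemma~\ref{lem:recipe}, we need two things for each class: a bound on the local rank, and an $N$-wise faithful generator for every constant $N$.

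\subsection{Sparse polynomials}

\begin{lemma}\label{lem:sparse}
The $s$-sparse polynomials of individual degree at most $\delta$ have local rank $(\delta+1)^k$. For constant $N$ and $\delta$, they have an explicit $N$-wise faithful generator with $O(1)$ seeds and degree $(ns)^{O(1)}$.
\end{lemma}

\begin{proof}
The class is coefficient-closed, which gives the local rank. A polynomial of degree at most $c$ in $c$ members has at most $(cs+1)^c$ monomials and individual degree at most $c\delta$. Klivans and Spielman \cite{KS01} give, in any characteristic, explicit hitting sets of size polynomial in the number of variables, the sparsity and the degree. A curve interpolated through such a set is a hitting set generator with one seed and degree $(ns)^{O(1)}$. Apply Lemma~\ref{lem:tuples}.
\end{proof}

\subsection{Read-once formulas}

\begin{lemma}\label{lem:rof}
Read-once formulas have local rank $4k$. For every $N$ there is a constant $c$ such that $\SV_c$ is $N$-wise faithful for them.
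\end{lemma}

The proof needs two lemmas. The first is due to Minahan and Volkovich, and we include a proof for completeness.

\begin{lemma}[\cite{MV18}]\label{lem:mv}
If $g$ is a nonzero read-once formula, then $g\circ\SV_1\neq0$.
\end{lemma}

\begin{proof}
Put $t=u_1\prod_l(z_1-\alpha_l)$, so that $(\SV_1)_i=t/(z_1-\alpha_i)$. We show by induction that a nonconstant formula becomes a polynomial of positive degree in $t$ over $\F(z_1)$. This is clear for leaves and for products.

Consider a sum $g+h$ with $g$ nonconstant. For some $e\geq1$, the coefficient of $t^e$ in $g\circ\SV_1$ is a nonzero rational function of $z_1$. It vanishes at infinity, so it has a finite pole. This pole is at some $\alpha_i$ with $x_i$ occurring in $g$. As $x_i$ does not occur in $h$, the coefficient of $t^e$ in $h\circ\SV_1$ has no pole there. So the two do not cancel.
\end{proof}

The second is an analogue, for algebraic rank, of the concentration of invertible matrix products in \cite{AGKS15}.

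\begin{lemma}\label{lem:chain}
Let $\E$ be algebraically closed. For $j=1,\ldots,D+1$, let $\phi_j:\E^D\times\E\to\E^D$ be a polynomial map, and let $\beta_j\in\E$ be such that $\phi_j(\cdot,\beta_j)$ is an invertible affine map. Fix $q_0\in\E^D$, and put $q_j=\phi_j(q_{j-1},\xi_j)$ for variables $\xi_1,\ldots,\xi_{D+1}$. Then there is an index $j$ such that, for every polynomial $Q$,
\[
  Q(q_{D+1})\big|_{\xi_j=\beta_j}=0\quad\Longrightarrow\quad Q(q_{D+1})=0.
\]
\end{lemma}

\begin{proof}
Let $X_j\subseteq\E^D$ be the Zariski closure of the set of values of $q_j$. It is irreducible and contains $\phi_j(X_{j-1},\beta_j)$, which is closed and has the same dimension as $X_{j-1}$. The dimension cannot increase $D+1$ times, so $X_j=\phi_j(X_{j-1},\beta_j)$ for some $j$. Thus the values of $q_j$ with $\xi_j=\beta_j$ are dense in $X_j$.

For fixed $\xi_{j+1},\ldots,\xi_{D+1}$, the quantity $Q(q_{D+1})$ is a polynomial function of $q_j$. If it vanishes on a dense subset of $X_j$, then it vanishes on all of $X_j$.
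\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rof}]
Along a path in a formula, each gate maps the incoming value $z$ to $z+h$ or to $zh$, where $h$ is the subformula hanging off the path. So a path acts by an affine map $z\mapsto Az+B$.

\paragraph{Local rank.}
If $g$ has no leaf with a variable of $\x_Y$, take $g$ itself. Otherwise, the paths from the root to these leaves split at their branching gates into fewer than $2k$ segments. For each segment, $A$ is a product of disjoint subformulas, and $B$ is obtained by feeding $0$ into the segment. Both are $Y$-free read-once formulas. Since $g$ is a polynomial over $\F$ in $\x_Y$ and in these $A$'s and $B$'s, the local rank is at most $4k$.

\paragraph{Finding a common chain.}
Call a list of variables a \emph{chain} for a formula if either none of them occurs in it, or they hang off some root-to-leaf path at distinct gates, in the listed order or in its reverse. A sublist of a chain is a chain.

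Any set of $2^{L+1}$ variables contains a chain of length $L$. Indeed, this is clear if half of them do not occur. Otherwise, walk down from the root, always moving to a child that contains at least as many of the variables as its sibling. The count starts at $2^L$ or more, ends at $1$, and at most halves in each step. So it drops at least $L$ times, and we pick one variable that is left behind at each of $L$ drops.

Apply this to $N$ formulas in turn. After each one, use the Erd\H{o}s--Szekeres theorem to pass to a sublist on which the new order is the old order or its reverse. This gives a constant $c(N)$ such that any set of more than $c(N)$ variables contains a common chain of length $2N+1$ for the $N$ formulas.

\paragraph{Faithfulness.}
Let $g_1,\ldots,g_N$ be read-once formulas. Replace each maximal subformula that computes zero by the leaf $0$. Then the children of all product gates are nonzero polynomials. Let $\va=\SV_1$, viewed as a point over $\F(u_1,z_1)$. By Lemma~\ref{lem:mv}, all these children are nonzero at $\va$. This point plays the role of the justifying assignments of \cite{SV15}.

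Let $P\in\F[g_1,\ldots,g_N]$ be nonzero, and let $S$ be a minimal set with $P_S:=P(\x_S,\va_{\bar S})\neq0$. By minimality, $P_S$ becomes zero on setting $x_i=a_i$ for any one $i\in S$. We claim that $|S|\leq c(N)$. By Lemma~\ref{lem:revive}, this gives $P\circ\SV_{c(N)+1}\neq0$ and completes the proof.

Suppose not. Take a common chain $\xi_1,\ldots,\xi_{2N+1}$ in $\x_S$, and let $\beta_j$ be the coordinate of $\va$ corresponding to $\xi_j$. Set the variables outside $S$ according to $\va$. Adjoin the variables of $\x_S$ that are not in the chain to $\F(u_1,z_1)$, and let $\E$ be the algebraic closure of the resulting field.

Cut the path of $g_l$ into $2N+1$ consecutive pieces, each with exactly one chain variable hanging off it. Then
\[
  g_l=\psi_{l,1}\circ\cdots\circ\psi_{l,2N+1}(\kappa_l)
  \quad\text{or}\quad
  g_l=\psi_{l,2N+1}\circ\cdots\circ\psi_{l,1}(\kappa_l),
\]
where $\kappa_l\in\E$ and $\psi_{l,j}$ is an affine map with coefficients in $\E[\xi_j]$. If the chain does not occur in $g_l$, take identity maps. The slope of $\psi_{l,j}$ is a product of children of product gates. It is nonzero at $\xi_j=\beta_j$, because it is still nonzero after all the other variables are set according to $\va$.

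Record $N$ affine maps $z\mapsto Az+B$ as a point of $\E^{2N}$, and let $q_0$ consist of identity maps. Let $\phi_j$ compose the $l$-th map with $\psi_{l,j}$, on the right or on the left according to the two cases above. Composition on either side with a fixed invertible affine map acts on the pair $(A,B)$ as an invertible affine map. So Lemma~\ref{lem:chain} applies with $D=2N$.

Now $P_S$ is a polynomial over $\E$ in the coordinates of $q_{2N+1}$, and it vanishes at $\xi_j=\beta_j$ for every $j$. Hence $P_S=0$, a contradiction.
\end{proof}

\subsection{Formulas of bounded depth and bounded occurrence}

We follow the depth recursion of \cite{ASSS16}. The hypothesis that we carry through it is faithfulness itself, so there is no inseparable degree to control.

\begin{lemma}\label{lem:occur}
Let $\C$ have local rank $\lambda$.
\begin{enumerate}
\item[(1)] The class $\C_{\Delta,r}$ has local rank $\lambda_\Delta(k)=rk(\lambda(k)+r\Delta)$.
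\item[(2)] Let $\Delta\geq1$. If $G$ is $rN^2\lambda_{\Delta-1}(N)$-wise faithful for $\C_{\Delta-1,r}$, then $G+\SV_N$ is $N$-wise faithful for $\C_{\Delta,r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $Y$, call a node \emph{active} if some leaf at or below it contains a variable of $\x_Y$.

(1) If the root is not active, take the formula itself. Otherwise there are at most $rk$ active leaves and at most $rk\Delta$ active gates. List the following polynomials:
\begin{itemize}
\item for each active leaf, the at most $\lambda(k)$ members of $\C$ given by the local rank;
\item for each active sum or product gate, the sum or product of its inactive children, if any;
\item for each other active gate, its at most $r$ inactive children.
\end{itemize}
These are at most $\lambda_\Delta(k)$ members of $\C_{\Delta,r}$, all $Y$-free. By induction up the tree, each active node computes a polynomial in these and in $\x_Y$.

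(2) Let $g_1,\ldots,g_\ell\in\C_{\Delta,r}$ be algebraically independent, with $\ell\leq N$. Choose $Y$ of size $\ell$ by Fact~\ref{fact:basic}(2), and let $\sigma=\sigma_{G,Y}$. If the root of $g_i$ is a sum or a product, separate its active children from the others, and write
\[
  g_i=\tilde g_i+c_i\qquad\text{or}\qquad g_i=\tilde g_i\cdot c_i,
\]
with $c_i$ being $Y$-free. In the remaining cases put $\tilde g_i=g_i$. Translations and nonzero scalings preserve independence, so the $\tilde g_i$ are independent over $\F(\x_{\bar Y})$.

Each $\tilde g_i$ is a polynomial in at most $rN$ members of $\C_{\Delta-1,r}$. By (1), the $Y$-coefficients of all the $\tilde g_i$ lie in an algebra $R_0$ generated by at most $rN^2\lambda_{\Delta-1}(N)$ members of $\C_{\Delta-1,r}$ that are $Y$-free. So $\sigma$ is injective on $R_0$, and it extends to an embedding of $\Frac R_0$ in $\F(\w)$. By Fact~\ref{fact:basic}(1), the $\sigma(\tilde g_i)$ are independent over $\F(\w)$.

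Finally, $\sigma(c_i)\in\F(\w)$. In the product case, $c_i$ is a product of nonzero members of $\C_{\Delta-1,r}$, so $\sigma(c_i)\neq0$. Hence the $\sigma(g_i)$ are independent over $\F(\w)$ as well, and Lemma~\ref{lem:revive} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define constants $N_\Delta=(k+1)\lambda_\Delta(k)$ and $N_{j-1}=rN_j^2\lambda_{j-1}(N_j)$ for $j=\Delta,\ldots,1$. Let $G$ be the $N_0$-wise faithful generator for $\C$ from Lemma~\ref{lem:sparse} or Lemma~\ref{lem:rof}. Applying Lemma~\ref{lem:occur} repeatedly shows that $G+\SV_{N_1+\cdots+N_\Delta}$ is $N_\Delta$-wise faithful for $\C_{\Delta,r}$. By Lemma~\ref{lem:recipe}, adding $\SV_k$ gives the required generator.
\end{proof}

\subsection{Applications to PIT}

\begin{proof}[Proof of Corollary~\ref{cor:pit}]
Let $\Phi$ be the generator of Theorem~\ref{thm:main}, and let $P=A(f_1,\ldots,f_m)$ be nonzero. Then $P\circ\Phi$ is a nonzero polynomial in $O(1)$ variables, of degree at most $D=d\cdot\deg\Phi$. So the image under $\Phi$ of a grid of side $D+1$ is a hitting set, and its size is $(nsd)^{O(1)}$. Models (i)--(iii) are special cases with $\Delta=0$, because $k$ products have algebraic rank at most $k$, and a sum of univariates is a read-once formula.

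To test independence, interpolate the polynomials $f_i\circ\Phi$. They have $O(1)$ variables and degree at most $D$. By Fact~\ref{fact:basic}(3), they are independent if and only if their monomials of degree at most $D^k$ are linearly independent. This is a rank computation of polynomial size.
\end{proof}

\subsection{Polynomials of low total degree}

Here we use the classical fact that a few equations of low degree cut out a variety that is covered by lines.

\begin{proof}[Proof of Theorem~\ref{thm:lowdeg}]
We may assume that $\F$ is algebraically closed. Let $P=A(f_1,\ldots,f_m)\neq0$. Choose a monomial of $P$ with as few variables as possible, and set all other variables to zero. This increases neither the degrees nor the algebraic rank. So we may assume that $x_1\cdots x_n$ divides $P$, and we must show that $n\leq k\delta$.

Let $f_1,\ldots,f_\ell$ be a transcendence basis of $\{f_1,\ldots,f_m\}$, so that $\ell\leq k$. Then $P$ satisfies a relation
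\[
  \sum_{e=0}^tB_e(f_1,\ldots,f_\ell)\,P^e=0,\qquad B_t(f_1,\ldots,f_\ell)\neq0.
\]
Choose $\va\in\F^n$ at which neither $P$ nor $B_t(f_1,\ldots,f_\ell)$ vanishes.

For $i\leq\ell$ and $1\leq j\leq\delta$, the coefficient of $z^j$ in $f_i(\va+z\vb)$ is a homogeneous polynomial of degree $j$ in $\vb$, or zero. Suppose $n>k\delta$. Then these at most $k\delta$ forms have a common zero $\vb\neq0$, and $f_1,\ldots,f_\ell$ are constant on the line $\va+z\vb$.

It follows that $P(\va+z\vb)$ is a root of a nonzero univariate polynomial over $\F$. So it equals the nonzero constant $P(\va)$. But it is divisible by $a_i+zb_i$ for every $i$, and some $b_i$ is nonzero. This contradiction shows that $n\leq k\delta$. The statement about $\SV_{k\delta}$ now follows from Lemma~\ref{lem:revive} with $G=0$.
\end{proof}

\section{Conclusion and open problems}

Whether $k$ products in $k$ variables are algebraically independent is governed by their factors taken $k+1$ at a time, in every characteristic. For the classes studied here, this removes both the inseparable degree and the length of the products from the cost of a faithful homomorphism. We leave the following questions open.

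\begin{itemize}
\item Is there a faithful generator with $O(1)$ seeds and polynomial degree for constantly many sparse polynomials of \emph{unbounded} individual degree in small characteristic? Is there one for products of such polynomials, even in characteristic zero? These polynomials have unbounded local rank, so Lemma~\ref{lem:recipe} does not help.

\item Can the exponent in Corollary~\ref{cor:pit} be made polynomial in $k$? Our bound is doubly exponential for sparse factors, and of tower type for read-once formulas.

\item Can algebraic independence over finite fields be tested in randomised polynomial time when the rank is unbounded? Our test makes no use of the inseparable degree, but it is efficient only for constant rank.
\end{itemize}

\begin{thebibliography}{AGKS15}

\bibitem[AGKS15]{AGKS15}
M.~Agrawal, R.~Gurjar, A.~Korwar, and N.~Saxena.
Hitting-sets for ROABP and sum of set-multilinear circuits.
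\emph{SIAM J. Comput.}, 44(3):669--697, 2015.

\bibitem[AM69]{AM69}
M.~F. Atiyah and I.~G. Macdonald.
\emph{Introduction to Commutative Algebra}. Addison-Wesley, 1969.

\bibitem[ASSS16]{ASSS16}
M.~Agrawal, C.~Saha, R.~Saptharishi, and N.~Saxena.
Jacobian hits circuits: Hitting sets, lower bounds for depth-$D$ occur-$k$ formulas and depth-3 transcendence degree-$k$ circuits.
\emph{SIAM J. Comput.}, 45(4):1533--1562, 2016.

\bibitem[BG84]{BG84}
R.~Bieri and J.~R.~J. Groves.
The geometry of the set of characters induced by valuations.
\emph{J. Reine Angew. Math.}, 347:168--195, 1984.

\bibitem[BGV23]{BGV23}
P.~Bisht, N.~Gupta, and I.~Volkovich.
Towards identity testing for sums of products of read-once and multilinear bounded-read formulae.
In \emph{FSTTCS}, 2023.

\bibitem[BMS13]{BMS13}
M.~Beecken, J.~Mittmann, and N.~Saxena.
Algebraic independence and blackbox identity testing.
\emph{Inf. Comput.}, 222:2--19, 2013.

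\bibitem[BV25]{BV25}
P.~Bisht and I.~Volkovich.
On solving sparse polynomial factorization related problems.
\emph{Comput. Complex.}, 2025.

\bibitem[ChS26]{ChS26}
A.~Chuyoon and A.~Shpilka.
On factorization of sparse polynomials of bounded individual degree.
arXiv:2603.07589, 2026.

\bibitem[CS18]{CS18}
P.~Chatterjee and R.~Saptharishi.
Constructing faithful homomorphisms over fields of finite characteristic.
arXiv preprint, December 2018.

\bibitem[DDS21]{DDS21}
P.~Dutta, P.~Dwivedi, and N.~Saxena.
Deterministic identity testing paradigms for bounded top-fanin depth-4 circuits.
In \emph{CCC}, 2021. arXiv:2304.11325.

\bibitem[EP05]{EP05}
A.~J. Engler and A.~Prestel.
\emph{Valued Fields}. Springer, 2005.

\bibitem[GW25]{GW25}
Z.~Guo and S.~Wang.
Deterministic depth-4 PIT and normalization.
arXiv:2504.15143, 2025.

\bibitem[Kal85]{Kal85}
K.~Kalorkoti.
A lower bound for the formula size of rational functions.
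\emph{SIAM J. Comput.}, 14(3):678--687, 1985.

\bibitem[KS01]{KS01}
A.~Klivans and D.~A. Spielman.
Randomness efficient identity testing of multivariate polynomials.
In \emph{STOC}, pages 216--223, 2001.

\bibitem[KST26]{KST26}
N.~Kaplan, A.~Shpilka, and Y.~Tal.
PIT and reconstruction for sums of powers.
arXiv:2611.07106, 2026.

\bibitem[MV18]{MV18}
D.~Minahan and I.~Volkovich.
Complete derandomization of identity testing and reconstruction of read-once formulas.
\emph{ACM Trans. Comput. Theory}, 10(3), 2018.

\bibitem[P{\l}o05]{Plo05}
A.~P{\l}oski.
Algebraic dependence of polynomials after O.~Perron and some applications.
In \emph{Computational Commutative and Non-Commutative Algebraic Geometry}, pages 167--173. IOS Press, 2005.

\bibitem[PSS18]{PSS18}
A.~Pandey, N.~Saxena, and A.~Sinhababu.
Algebraic independence over positive characteristic: New criterion and applications to locally low-algebraic-rank circuits.
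\emph{Comput. Complex.}, 27(4):617--670, 2018.

\bibitem[SarV18]{SarV18}
S.~Saraf and I.~Volkovich.
Black-box identity testing of depth-4 multilinear circuits.
\emph{Combinatorica}, 38(5):1205--1238, 2018.

\bibitem[SV15]{SV15}
A.~Shpilka and I.~Volkovich.
Read-once polynomial identity testing.
\emph{Comput. Complex.}, 24(3):477--532, 2015.

\end{thebibliography}

\end{document}
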